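\documentclass[11pt]{article}
\usepackage[british]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rm}{Rm}

\title{\bfseries A complete metric with holonomy $G_2$ on $\bR^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

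\begin{abstract}
We prove that $\bR^7$ carries a complete Riemannian metric whose holonomy group is equal to $G_2$. The metric is invariant under a cohomogeneity two action of $\SO(4)$. We use this action to reduce the torsion-free condition to one scalar equation, that of maximal surfaces in a Lorentzian three-manifold. An entire solution is obtained by a variational argument, and we show that the resulting structure closes smoothly and is complete.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Special holonomy is the main source of complete Ricci-flat metrics. In many of the classical examples the curvature is concentrated around a compact calibrated cycle, and one may ask whether any topology is needed at all. For most of the Ricci-flat special geometries it is not. The Taub-NUT metric is a complete non-flat Calabi-Yau metric on $\bC^2$ \cite{LeBrun}, and it has hyperK\"ahler generalisations on $\bR^{4n}$ \cite{GRG}. Li \cite{Li}, Conlon \& Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz} found complete non-flat Calabi-Yau metrics on $\bC^n$ for $n\geqslant3$. Cveti\v c, Gibbons, L\"u \& Pope \cite{CGLP} found a complete metric with holonomy $\mathrm{Spin}(7)$ on $\bR^8$.

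This leaves the group $G_2$. The first complete metrics with this holonomy were constructed by Bryant \& Salamon \cite{BS} on vector bundles over $S^3$, $S^4$ and $\bC P^2$. Further examples of cohomogeneity one are given in \cite{BGGG,FHN1}, and Foscolo, Haskins \& Nordstr\"om have developed analytic constructions that yield infinitely many topological types \cite{FHN2,FHN3}. To the best of our knowledge, none of the complete examples in the literature is contractible. The purpose of this paper is to show that \emph{$\bR^7$ admits a complete metric with holonomy equal to $G_2$}, see Theorem~\ref{thm:main}.

Our reduction is related to the notion of multi-moment map, due to Madsen \& Swann \cite{MS1,MS2}. Contracting an invariant closed form with suitable multivectors from the symmetry algebra gives closed one-forms, and their primitives are natural coordinates on the orbit space. In \cite{MS1,MS3} this is applied to torus actions on $G_2$-manifolds. We consider the subgroup $\SO(4)$ of $G_2$. Here the orbit space is a surface, while the multi-moment maps of the three-form and the four-form supply three invariant functions. It turns out that the structure is torsion-free when the surface that they trace out is maximal for a certain Lorentzian metric. This is a scalar equation with a concave Lagrangian, so global solutions can be found by comparison arguments, with no need for a small parameter.

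Maximal submanifolds have appeared in $G_2$-geometry before, in the work of Baraglia \cite{Baraglia} and Donaldson \cite{Donaldson} on coassociative fibrations, where they have higher codimension. Multi-moment maps for non-Abelian symmetries of given $G_2$-manifolds are used in \cite{KL,AT} to study calibrated submanifolds. The scale-invariant solutions of our equation correspond to nearly K\"ahler structures of cohomogeneity one, as studied by Foscolo \& Haskins \cite{FH}. On the analytic side, we use the variational approach to maximal surfaces of Bartnik \& Simon \cite{BaSi} and the regularity theory of Bartnik \cite{Bartnik}. The idea of producing an entire solution by rescaling solutions that lie on one side of a cone is taken from Hardt \& Simon \cite{HS}.

In section~\ref{sec:red} we carry out the reduction. Section~\ref{sec:comp} describes some explicit surfaces, which serve as barriers for the construction of an entire weak solution in section~\ref{sec:ex}. The regularity of this solution, in the interior and at the boundary, is the subject of section~\ref{sec:reg}. In the final section we add the singular orbits, prove completeness and determine the holonomy.

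\section{Reduction by symmetry}
\label{sec:red}

A $G_2$-structure on a seven-manifold is a three-form $\phi$ that at each point can be written as
\begin{equation}\label{eq:std}
\phi=v_{123}+v_1(v_{45}+v_{67})+v_2(v_{46}-v_{57})-v_3(v_{47}+v_{56})
\end{equation}
for some coframe $v_1,\dots,v_7$. It determines a metric $g$ for which this coframe is orthonormal, and the four-form
\[
{*\phi}=v_{4567}+v_{23}(v_{45}+v_{67})+v_{31}(v_{46}-v_{57})-v_{12}(v_{47}+v_{56}).
\]
The structure is \emph{torsion-free} if $\phi$ and $*\phi$ are closed. Then $\phi$ is parallel and $g$ is Ricci-flat. If the manifold is simply-connected, the holonomy group is all of $G_2$ unless there is a non-zero parallel vector field \cite{Bryant}.

\subsection{Invariant forms}

Take two copies of $\SU(2)$. Let $e_i$ and $\tilde e_i$ be the left-invariant one-forms dual to a basis $E_i$ of $\su(2)$, chosen so that $de_1=e_{23}$ and cyclically. Write $\cO$ for the quotient of $\SU(2)\times\SU(2)$ by the circle generated by $(E_3,E_3)$. The map
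\begin{equation}\label{eq:polar}
(\sigma,w,[\gamma,\tilde\gamma])\longmapsto(\sigma\Ad_{\tilde\gamma}E_3,\;w\gamma\tilde\gamma^{-1})\in\bR^3\oplus\bR^4,\qquad\sigma,w>0,
\end{equation}
exhibits $\cO\cong S^2\times S^3$ as the principal orbit of a linear action of $\SO(4)$ on $\bR^7$. On $\cO$ we have the invariant forms
\begin{gather*}
\eta=e_3-\tilde e_3,\qquad\omega_0=e_{12}+\tilde e_{12},\\
\omega_1=e_2\wedge\tilde e_1-e_1\wedge\tilde e_2,\qquad\omega_2=\tilde e_{12}-e_{12},\qquad\omega_3=e_1\wedge\tilde e_1+e_2\wedge\tilde e_2.
\end{gather*}
They satisfy $\omega_i\wedge\omega_j=0$ for $i\ne j$, $\omega_1^2=\omega_2^2=\omega_3^2=-\omega_0^2$, and
\begin{equation}\label{eq:str}
d\eta=-\omega_2,\qquad d\omega_0=0,\qquad d\omega_1=\eta\wedge\omega_3,\qquad d\omega_3=-\eta\wedge\omega_1.
\end{equation}
Let $\theta_i$ be the pull-back of $e_i$ under $\gamma\tilde\gamma^{-1}$, and let $\xi_i$ be the components of the unit vector $\Ad_{\tilde\gamma}E_3$. The forms $e_i-\tilde e_i$ are the components of $(\theta_1,\theta_2,\theta_3)$ in the frame $\Ad_{\tilde\gamma}E_i$. Hence
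\begin{equation}\label{eq:theta}
\eta=\sum\xi_i\theta_i,\qquad\omega_0+\omega_1=(e_1-\tilde e_1)\wedge(e_2-\tilde e_2)=\sum\xi_i\,d\theta_i.
\end{equation}

\subsection{The maximal surface equation}

Our unknown is a positive function $U(F,y)$ on an open subset of the half-plane $y>0$. Throughout the paper we write
\begin{equation}\label{eq:vars}
U=\tfrac12u^2,\quad y=\tfrac13\rho^3,\quad\sigma=\frac{\rho^2}u,\quad w=\frac u\rho,\quad z=\frac\sigma w=\frac{3y}{u^2},\quad f=\frac Fu,
\end{equation}
with $u>0$. The area of the graph in the Lorentzian metric
\begin{equation}\label{eq:lor}
w\,(-du^2+dF^2+u^{-2}dy^2)
\end{equation}
is
\[
\cA(U)=\int\rho^{-1}W\,dF\,dy,\qquad W=(1-u_F^2-U_y^2)^{1/2}.
\]
Say that $U$ is \emph{regular} if it is smooth, with $W>0$ and $U_y>0$. In this case we put
\[
n=1/U_y,\qquad a=nu_F,\qquad b=nW,\qquad D=ua,\qquad K=\rho b,
\]
so that
\begin{equation}\label{eq:dF}
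n^2=1+a^2+b^2,\qquad D\,dF=n\,dU-dy.
\end{equation}
The Euler-Lagrange equation of $\cA$ is
\begin{equation}\label{eq:M}
\cM(U):=\partial_y\Bigl(\frac1K\Bigr)+\frac1u\,\partial_F\Bigl(\frac aK\Bigr)=0.
\end{equation}
It is invariant under translations in $F$ and under the rescalings
\[
(S_\lambda U)(F,y)=\lambda^{-2}U(\lambda F,\lambda^2y),\qquad\lambda>0.
\]
We call $U$ \emph{homogeneous} if it is fixed by each $S_\lambda$. The equation also has a dual form.

\begin{lemma}\label{lem:dual}
Let $U$ be a regular solution of \eqref{eq:M} with $a>0$ on a simply-connected domain. Then there is a function $G$ with
\begin{equation}\label{eq:dG}
K\,dG=n\,dy-dU.
\end{equation}
The functions $(G,U)$ are local coordinates, in which
\begin{equation}\label{eq:Mdual}
\partial_U\Bigl(\frac1D\Bigr)+\frac1\rho\,\partial_G\Bigl(\frac bD\Bigr)=0.
\end{equation}
\end{lemma}

\begin{proof}
On passing to the coordinates $(U,y)$, the operators $\partial_F$ and $\partial_y$ become $(D/n)\partial_U$ and $\partial_y+n^{-1}\partial_U$. Differentiating $(n/K)^2=(1/K)^2+(a/K)^2+\rho^{-2}$ gives $n\partial_U(n/K)=\partial_U(1/K)+a\partial_U(a/K)$. Thus $\cM(U)=\partial_y(1/K)+\partial_U(n/K)$ in these coordinates, and \eqref{eq:M} says that $(n\,dy-dU)/K$ is closed. Now interchange $(F,U,u,a,D)$ with $(G,y,\rho,b,K)$. The same calculation shows that \eqref{eq:Mdual} is equivalent to $(n\,dU-dy)/D$ being closed, which holds by \eqref{eq:dF}.
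\end{proof}

\begin{proposition}\label{prop:G2}
Let $U$ be a regular solution of \eqref{eq:M} with $a>0$ on a domain $\Omega$, and put $\mu=(n\,dF-a\,du)/b$. Then
\begin{equation}\label{eq:phi}
\phi=d\beta,\qquad\beta=u\,\omega_1+\mu\wedge\eta+F\omega_0,
\end{equation}
is an $\SO(4)$-invariant torsion-free $G_2$-structure on $\Omega\times\cO$. Its volume form is $\frac12(nK)^{-1}dy\wedge dF\wedge\eta\wedge\omega_1^2$, and in its metric
\begin{equation}\label{eq:grad}
|du|\leqslant\rho n,\qquad|dF|\leqslant\rho n,\qquad|dG|\leqslant un.
\end{equation}
\end{proposition}

\begin{proof}
Since $dF=(a\,du+b\mu)/n$, the tensor $k_0=du^2+\mu^2-dF^2$ is a Riemannian metric on $\Omega$. It has $|du|^2=1+a^2$ and $|dF|^2=a^2+b^2$. Its area form is
\[
dA=\frac{du\wedge\mu}n=\frac{du\wedge dF}b=\frac{dy\wedge dF}{unb},
\]
and its Hodge operator is given by
\[
{\star du}=n\mu-b\,dF,\qquad{\star\mu}=a\,dF-n\,du,\qquad{\star dF}=a\mu-b\,du.
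\]
Using \eqref{eq:dF} and \eqref{eq:dG}, we find
\begin{equation}\label{eq:stars}
w\,{\star\mu}=-\rho\,d\rho,\quad w\,{\star dF}=-dG,\quad w\,{\star du}=\frac{u\,dF-a\,dy}K,\quad\mu=\frac{b\,dU-\rho\,dG}D.
\end{equation}
Equations \eqref{eq:M} and \eqref{eq:Mdual} now give
\begin{equation}\label{eq:two}
d(w\,{\star du})=\frac{du\wedge dF}K=\frac{dA}\rho,\qquad d\mu=-\frac{d\rho\wedge dG}D=\frac u{\rho^3}\,dA.
\end{equation}
Therefore
\[
\phi=u\rho^{-3}dA\wedge\eta+du\wedge\omega_1+\mu\wedge\omega_2+dF\wedge\omega_0+u\eta\wedge\omega_3.
\]

Work at a point. Let $\rho v_1,\rho v_2$ be an oriented orthonormal coframe for $k_0$, and put $v_3=w\eta$. Then
\[
\phi=v_{123}+\rho\,(v_1\wedge\omega_1'+v_2\wedge\omega_2'+v_3\wedge\omega_3).
\]
By the definition of $k_0$, the pair $(\omega_1',\omega_2')$ is the image of $(\omega_1,\omega_2)$ under an element of $\SO_0(2,1)$, acting on the span of $\omega_1,\omega_2,\omega_0$. As $\mathrm{SL}(4,\bR)$ covers $\SO_0(3,3)$, this element is induced by a unimodular transformation of the span of $e_1,e_2,\tilde e_1,\tilde e_2$ that fixes $\omega_3$. Take $(v_4,\dots,v_7)$ to be the image of $\rho^{1/2}(e_2,\tilde e_1,e_1,-\tilde e_2)$ under this transformation. Then $\phi$ has the form \eqref{eq:std}. The metric induced on $\Omega$ is $\rho^{-2}k_0$, and \eqref{eq:grad} and the formula for the volume follow. We also read off
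\[
{*\phi}=\tfrac12\rho^2\omega_1^2+w\,({\star du}\wedge\eta\wedge\omega_1+{\star\mu}\wedge\eta\wedge\omega_2+{\star dF}\wedge\eta\wedge\omega_0)+\rho^{-1}dA\wedge\omega_3.
\]
By \eqref{eq:str},
\begin{multline*}
d{*\phi}=(\rho\,d\rho+w\,{\star\mu})\wedge\omega_1^2+\bigl(d(w\,{\star du})-\rho^{-1}dA\bigr)\wedge\eta\wedge\omega_1\\
+d(w\,{\star\mu})\wedge\eta\wedge\omega_2+d(w\,{\star dF})\wedge\eta\wedge\omega_0,
\end{multline*}
and each term vanishes by \eqref{eq:stars} and \eqref{eq:two}.
\end{proof}

\begin{remark}\label{rem:mm}
The variables above can be interpreted via multi-moment maps. The Lie kernel of $\su(2)\oplus\su(2)$ is $\su(2)\otimes\su(2)$, and by \cite[Proposition 3.2]{MS1} the multi-moment map $\nu$ of $\phi$ is obtained by evaluating $\beta$ on this module. Only the term $u\omega_1$ contributes, so $|\nu|=\sqrt2\,u$. The coefficients of $e_{123}$ and $\tilde e_{123}$ in $*\phi$ are the differentials of $\frac12\rho^2-G$ and $\frac12\rho^2+G$. Up to sign, these are the multi-moment maps of $*\phi$ for the two factors $\SU(2)$, in the sense of \cite{MS2}. Thus \eqref{eq:Mdual} is a maximal surface equation for the image of the multi-moment maps, and \eqref{eq:M} describes the conjugate surface.
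\end{remark}

\begin{example}\label{ex:flat}
Define a homogeneous function $U_0$ on the half-plane by
\[
9y^2=6u^3(u-F),\qquad\text{that is,}\qquad F=u-\tfrac16\sigma^3.
\]
Then $a=1/z$, $b=z/2$ and $n=a+b$. Equation \eqref{eq:dG} holds for $G=\frac12(\rho^2-w^4)$, so $U_0$ is a solution. We have $\mu=\sigma\,d(w^2)-\frac12\sigma^2d\sigma$, and \eqref{eq:theta} gives
\[
\beta+d(\tfrac16\sigma^3\eta)=\sum\sigma\xi_i\,d(w^2\theta_i)-\tfrac13\sigma^3\tilde e_{12}.
\]
Under \eqref{eq:polar} the right-hand side is a two-form on $\bR^7$ with linear coefficients. So $U_0$ describes the flat structure. Note that $U_0(F,0)=\frac12F_+^2$, where $F_+=\max(F,0)$. The negative $F$-axis corresponds to $\bR^3\setminus\{0\}$, whereas the whole of $\bR^4$ is mapped to the point $F=y=0$.
\end{example}

\section{Comparison surfaces}
\label{sec:comp}

We now allow graphs that are only weakly spacelike. From here on, $c$ and $C$ denote positive constants that may change from line to line.

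\begin{definition}
A locally Lipschitz function $U\geqslant0$ on a region in $\{y\geqslant0\}$ is \emph{admissible} if $U_y^2+U_F^2/2U\leqslant1$ almost everywhere, with the convention $0/0=0$.
\end{definition}

Along any smooth curve, an admissible function satisfies
\begin{equation}\label{eq:causal}
|\dot U|\leqslant(\dot y^2+2U\dot F^2)^{1/2}.
\end{equation}

There is a largest admissible function $U_\infty$ with the boundary values of $U_0$. For $F\leqslant0$ put $U_\infty=y$. For $F>0$ define it parametrically by
\begin{equation}\label{eq:gen}
F=D\tau,\qquad y=\tfrac12D^2(\sinh\tau\cosh\tau-\tau),\qquad u=D\sinh\tau,\qquad D,\tau>0.
\end{equation}
Here $U_y=\tanh\tau$ and $u_F=1/\cosh\tau$. Thus $U_\infty$ is homogeneous, admissible and non-decreasing in $F$. Its graph is ruled by null curves, which we call \emph{generators}. These are the \emph{vertical} ones, on which $F\leqslant0$ is constant, and the \emph{curved} ones, given by \eqref{eq:gen} with $D$ constant.

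Written in terms of $u$, inequality \eqref{eq:causal} reads $|\dot u|\leqslant(\dot F^2+\dot y^2/u^2)^{1/2}$. The right-hand side decreases with $u$, and equality holds on generators. Integrating along their projections shows that any admissible $U$ with $U(F,0)=\frac12F_+^2$ has $U\leqslant U_\infty$.

On the graph of $U_\infty$ over $F>0$ we have
\begin{equation}\label{eq:null}
f=\frac\tau{\sinh\tau},\qquad\frac yU=\tfrac23z=\coth\tau-\frac{f^2}\tau.
\end{equation}
For small $\tau$ this gives $z=\tau+O(\tau^3)$ and $f=1-\frac16\tau^2+O(\tau^4)$. Hence, on any graph with $U_0\leqslant U\leqslant U_\infty$,
\begin{equation}\label{eq:pinch}
0\leqslant1-f-\tfrac16z^2\quad\text{everywhere},\qquad1-f-\tfrac16z^2\leqslant Cz^4\quad\text{for small }z.
\end{equation}

To find supersolutions, regard $y$, $a$ and $n$ as functions of $(F,u)$. Then $n=y_U$ and $ua=-y_F$, so $n_F=-(ua)_U$. Substituting this and $b\,db=n\,dn-a\,da$ in \eqref{eq:M}, we get
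\begin{equation}\label{eq:Mexp}
-u^2Kb^2\cM(U)=\frac{b^2}z+(1+a^2)un_u-2anua_u-a^2n-(n^2-1)ua_F.
\end{equation}
Suppose $U$ is homogeneous. Then $z$ is a function of $f$, with $a=-z'/3$ and $n=af+\frac23z$. The right-hand side of \eqref{eq:Mexp} becomes $b^2/z+af-\frac23za^2-Ea'$, where
\[
E=\tfrac49z^2+f^2-1.
\]
In terms of $Z=z^2$ and $\alpha=az=-Z'/6$, this gives
\begin{equation}\label{eq:hom}
-zu^2Kb^2\cM(U)=\tfrac73\alpha f+\tfrac49Z-1-2\alpha^2+\frac{2\alpha^2(1-f^2)}Z-E\alpha'.
\end{equation}

\begin{lemma}\label{lem:super}
Let $h(F)$ be a smooth function with $|h'|\leqslant1$, such that $h''$ has compact support in $\{h>0\}$. For $\varepsilon>0$, define $V^{h,\varepsilon}=\frac12u^2$ by
\[
9y^2=Au^4+6\varepsilon h(F)u^3,\qquad A=\tfrac94(1+2\varepsilon^2),
\]
and put $t=\varepsilon h/u$. If $\varepsilon$ is small, then on the set $\{t\geqslant-\varepsilon^2,\ 0<y\leqslant1\}$ the function $V^{h,\varepsilon}$ is regular, $b$ has a positive lower bound and $\cM(V^{h,\varepsilon})\leqslant0$. Where $t=-\varepsilon^2$, we have $y/V^{h,\varepsilon}=(1-\frac23\varepsilon^2)^{1/2}$.
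\end{lemma}

\begin{proof}
We have $Z=z^2=A+6t$, which gives the last assertion. It also gives $Z\geqslant2$, so $u$ is bounded. Put $\alpha=-\varepsilon h'$. Differentiation yields $a=\alpha/z$ and $n=(2A+9t)/3z$, and so
\[
Zb^2=2A\varepsilon^2+(4A-6)t+9t^2-\alpha^2.
\]
This is increasing in $t$ and is at least $\frac12\varepsilon^2$ at $t=-\varepsilon^2$. The bound on $b$ follows.

When $h$ is affine and non-constant, the surface is a translate of a homogeneous one, with $\alpha$ constant and $\alpha f=-t$. So \eqref{eq:hom} applies. In general, $h''$ enters \eqref{eq:Mexp} only through $a_F$, and we obtain
\[
-zu^2Kb^2\cM(V^{h,\varepsilon})=2(\varepsilon^2-\alpha^2)+\frac{6\alpha^2+At}{3Z}+(n^2-1)\,u\,\varepsilon h''.
\]
The first two terms sum to at least $(6\varepsilon^2+At)/3Z$, which is positive. The last is non-zero only where $t>0$. There $n^2-1\leqslant C(\varepsilon^2+t)(1+t)/Z$ and $u(1+t)=u+\varepsilon h$ is bounded, so this term is at most $C\varepsilon(\varepsilon^2+t)/Z$ in modulus.
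\end{proof}

\section{Existence}
\label{sec:ex}

\subsection{Weak solutions}

By a \emph{box} we mean a set $B=[F_1,F_2]\times[0,y_1]$. An admissible function on $B$ is a \emph{maximiser} if it maximises $\cA$ amongst admissible functions with the same values on $\partial B$.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item[(i)] For each admissible function on $B$ there is a unique maximiser with the same boundary values.
\item[(ii)] If two maximisers are ordered on $\partial B$, then they are ordered on $B$.
\item[(iii)] A uniform limit of maximisers is a maximiser.
\item[(iv)] Let $U$ be a maximiser and $O$ an open subset of the interior of $B$. Suppose $V$ is continuous on $\overline O$, regular on $\overline O\cap\{y>0\}$, and has $b\geqslant c$. If $\cM(V)\leqslant0$ on $O$ and $U\leqslant V$ on $\partial O$, then $U\leqslant V$ on $O$. The same holds with these three inequalities reversed.
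\end{enumerate}
\end{lemma}

\begin{proof}
The function $U_F^2/U$ is convex in $(U,U_F)$. So the competitors form a compact convex set for the uniform topology, and $\cA$ is concave and upper semi-continuous on it. This gives existence. Equality in the concavity inequality forces two maximisers to have the same $U_y$ almost everywhere, and so they agree. Part (ii) follows from uniqueness and the identity $\cA(\max(U,V))+\cA(\min(U,V))=\cA(U)+\cA(V)$.

For (iii), let $U_k\to U$ and let $\tilde U=\frac12\tilde u^2$ be the maximiser with the boundary values of $U$. For $\delta>0$, the functions $\tilde U+\delta$ and $\frac12(\tilde u-\delta)_+^2$ are admissible and have area at least $\cA(\tilde U)$. By semi-continuity and uniqueness, the maximisers with their boundary values tend to $\tilde U$ as $\delta\to0$. By (ii), these two maximisers enclose $U_k$ for large $k$. Hence $U=\tilde U$.

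For (iv), put $\chi=(U-V)_+$ on $O$ and extend by zero. Then $U-\chi$ is a competitor and $\chi\leqslant2y$. By concavity and integration by parts, the integral over $\{y\geqslant\delta\}$ defining $\cA(U)-\cA(U-\chi)$ is at most
\[
\int_{y\geqslant\delta}\chi\,\cM(V)\,dF\,dy+\int_{y=\delta}\frac\chi{\rho b}\,dF\leqslant C\delta^{2/3},
\]
where $b$ refers to $V$. Thus $U-\chi$ is also a maximiser, and $\chi=0$. The reversed statement is proved in the same way.
\end{proof}

\begin{definition}
A \emph{weak solution} on a half-strip or on the half-plane is a function with $U(F,0)=\frac12F_+^2$ that is a maximiser on each box. It is \emph{monotone} if $U\geqslant U_0$, $U_F\geqslant0$ and $S_\lambda U\leqslant U$ for all $\lambda\leqslant1$.
\end{definition}

We will apply the following results to the metric \eqref{eq:lor}.

\begin{theorem}[Bartnik {\cite[Theorems 6.4 and 3.1]{Bartnik}}]\label{thm:B}
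\begin{enumerate}
\item[(i)] A weakly spacelike hypersurface that locally maximises area is smooth, spacelike and of zero mean curvature, except along null geodesics that lie in the hypersurface and have no endpoint in its interior.
\item[(ii)] Let $\tau$ be a smooth function with timelike gradient on a compact region. Suppose the part $\{\tau\geqslant0\}$ of a smooth maximal hypersurface is compact, lies in this region and has no boundary points of the hypersurface. Then on $\{\tau\geqslant\delta\}$, for $\delta>0$, the unit normal is bounded in terms of $\delta$ and of bounds for $\tau$, $|d\tau|^{-1}$, the metric and their derivatives.
\end{enumerate}
\end{theorem}

In our notation, (ii) is a positive lower bound for $W$. Where such a bound holds, \eqref{eq:M} is uniformly elliptic and the usual interior estimates apply \cite[Chapters 6 and 13]{GT}.

\begin{lemma}\label{lem:mono}
Let $U$ be a monotone weak solution on the half-plane with $U(0,1)<1$. Then $U$ is a regular solution of \eqref{eq:M} on $\{y>0\}$, except along any curved generators that lie in its graph. At regular points
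\begin{equation}\label{eq:mono}
a\geqslant0,\qquad n\leqslant af+\tfrac23z,
\end{equation}
and consequently
\begin{equation}\label{eq:nbound}
\frac{3(1+b^2)}{4z}\leqslant n\leqslant\max\Bigl(\frac4z,\frac{2z}3\Bigr).
\end{equation}
If there are no such generators, then $a>0$ everywhere.
\end{lemma}

\begin{proof}
On a null geodesic of \eqref{eq:lor}, either $y$ is constant and $dF=\pm du$, or
\[
dF:dy:du=D:\pm u^2:(u^2+D^2)^{1/2}
\]
for a real constant $D$. Follow an inextendible null geodesic in the graph in the direction of decreasing $u$. Since $U>0$ for $y>0$, it reaches $y=0$, with $y$ decreasing. If it did so at a point with $F>0$, then $u-F\geqslant cy$ nearby, contradicting \eqref{eq:pinch}. So it starts from $u=y=0$ and $F\leqslant0$. If $D\ne0$, then $U>y$ along it, which is only possible in $F>0$. Hence the geodesic is a generator. Vertical generators are excluded, because $U(F,1)\leqslant U(0,1)<1$ for $F\leqslant0$. Theorem~\ref{thm:B}(i) now gives smoothness and $W>0$ away from curved generators.

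Differentiating $S_\lambda U\leqslant U$ at $\lambda=1$ gives $2yu_y\geqslant u-Fu_F$. As $0\leqslant u_F\leqslant1$ and $u>F_+$, we get $U_y>0$ and \eqref{eq:mono}. The lower bound in \eqref{eq:nbound} follows from $(1+b^2)/2n\leqslant n-a\leqslant n-af$. For $f\leqslant0$ the upper bound is immediate. For $f>0$ it follows from $n-af\geqslant n(1-f)\geqslant\frac16nz^2$. Finally, $U_F$ is a non-negative solution of the linearised equation and is not identically zero, so the strong maximum principle gives the last claim.
\end{proof}

\subsection{Homogeneous solutions}

\begin{proposition}\label{prop:hom}
The only homogeneous monotone weak solution with $U(0,1)<1$ is $U_0$.
\end{proposition}

\begin{proof}
If the graph contained one curved generator, it would contain all of them, and by continuity $U(0,1)=1$. So $U$ is regular with $a>0$. As $u-Fu_F=2yu_y>0$, the function $f$ is a coordinate on $\{y=1\}$. Its range is $(-\infty,1)$, and we may use \eqref{eq:hom}. For $|f|<1$ we have $\frac23z=n-af>(1-f^2)^{1/2}$. So $E>0$ everywhere, and in particular
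\begin{equation}\label{eq:Z}
Z(0)>\tfrac94,\qquad Z(\tfrac13)>2.
\end{equation}
Put $\Theta=Z-6\alpha(1-f)$. Then $\Theta'=-6(1-f)\alpha'$, and the equation becomes
\[
E\alpha'=R:=(2\alpha-1)(1-\alpha)+\Theta\Bigl(\frac49-\frac{\alpha(1+f)}{3Z}\Bigr).
\]
By \eqref{eq:pinch}, the function $m=Z/6(1-f)$ satisfies $m\leqslant1$ and tends to $1$ as $f\to1$. If $m\equiv1$ on $(\frac13,1)$, then $U=U_0$ by uniqueness for the differential equation. Suppose this is not so. Since $m'=\Theta/6(1-f)^2$, the function $\Theta$ is positive somewhere in $(\frac13,1)$. Since also $\Theta<Z\to0$ as $f\to1$, there is an $f_1\in(\frac13,1)$ at which $\Theta>0$ and $\Theta'<0$.

We claim that $\alpha'>0$ on $(-\infty,f_1]$. If not, consider the largest zero of $\alpha'$ below $f_1$. At this point $\Theta>0$, $R=0$ and $R'\geqslant0$. But $\alpha'=\Theta'=0$ gives $R'=-\alpha\Theta(\Theta+12\alpha)/3Z^2<0$, which proves the claim.

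Thus $Z$ is concave on $(-\infty,f_1]$. As $f\to-\infty$, the function $\alpha$ decreases to some $\alpha_\infty\in[0,1)$ and $\Theta$ increases to some $\Theta_\infty>0$. Moreover,
\[
-\Theta'=(6+o(1))\,R/|f|,\qquad R\geqslant\tfrac49\Theta-1.
\]
If $\Theta_\infty>\frac94$, then $\Theta$ grows faster than $f^2$, contradicting $\Theta<6(1-f)$. So $\Theta_\infty\leqslant\frac94$. The graph of $Z$ lies below its tangent lines, hence
\[
Z(f)\leqslant\Theta_\infty+6\alpha_\infty(1-f)\qquad\text{for }f\leqslant f_1.
\]
The first inequality of \eqref{eq:Z} now shows that $\alpha_\infty>0$. Therefore $R$ tends to $(2\alpha_\infty-1)(1-\alpha_\infty)+\frac12\Theta_\infty$, and this limit is zero because $\Theta$ is bounded. It follows that $\alpha_\infty<\frac12$ and $Z(\frac13)\leqslant2-2\alpha_\infty+4\alpha_\infty^2<2$. This contradicts \eqref{eq:Z}.
\end{proof}

If $U$ is a monotone weak solution, then $S_\lambda U$ decreases, as $\lambda\to0$, to a homogeneous monotone weak solution. When $U(0,1)<1$, the Proposition therefore gives
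\begin{equation}\label{eq:blow}
S_\lambda U\to U_0\qquad\text{as }\lambda\to0.
\end{equation}

\subsection{An entire solution}

\begin{theorem}\label{thm:ex}
There is a monotone weak solution $U$ on the half-plane with $U_0(0,1)<U(0,1)<1$.
\end{theorem}

\begin{proof}
Take $h=-F$ and $\varepsilon$ small in Lemma~\ref{lem:super}. Then $V^{h,\varepsilon}$ is homogeneous and increasing in $F$, and $\{t\geqslant-\varepsilon^2\}$ is the region $\{f\leqslant\varepsilon\}$. Here $Z=A-6\varepsilon f\leqslant6(1-f)$, so $V^{h,\varepsilon}\geqslant U_0$. On the curve $f=\varepsilon$ we have $y/V^{h,\varepsilon}\leqslant1-\frac13\varepsilon^2$. At the same points $F=O(\varepsilon y^{1/2})$, so \eqref{eq:null} gives $y/U_\infty\geqslant1-o(\varepsilon^2)$. Thus $V^{h,\varepsilon}>U_\infty$ on this curve. Define $V$ to be $\min(V^{h,\varepsilon},U_\infty)$ on $\{f\leqslant\varepsilon\}$ and $U_\infty$ elsewhere. It is admissible, homogeneous and non-decreasing in $F$, with $U_0\leqslant V\leqslant U_\infty$.

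Let $U_L$ be the maximiser on $[-L,1]\times[0,1]$ with the boundary values of $V$. We have $U_L\leqslant U_\infty$, so Lemma~\ref{lem:max}(iv) gives $U_L\leqslant V$. Next compare $U_L$ with $U_0(F-\delta,y)$, for $\delta>0$. Near $y=0$, the set where $U_L$ is the smaller lies in $\{F\leqslant\delta/2\}$. So $b=z/2$ is bounded below on this set, and Lemma~\ref{lem:max}(iv) shows that it is empty. Hence $U_L\geqslant U_0$.

By Lemma~\ref{lem:max}(ii) and (iii), the functions $U_L$ decrease, as $L\to\infty$, to a weak solution $U^\varepsilon$ on the half-strip $(-\infty,1]\times[0,1]$. It is the largest weak solution there that lies below $V$. For $\delta\geqslant0$ and $\lambda\leqslant1$, both $U^\varepsilon(F-\delta,y)$ and $S_\lambda U^\varepsilon$ are weak solutions below $V$. So $U^\varepsilon$ is monotone.

Fix $c_0$ with $U_0(0,1)<c_0<1$. We have $U^\varepsilon(0,1)=(1+2\varepsilon^2)^{-1/2}\geqslant1-\varepsilon^2$ and $U^\varepsilon_y\leqslant1$, so
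\[
(S_\lambda U^\varepsilon)(0,1)\geqslant1-\varepsilon^2/\lambda^2.
\]
Together with \eqref{eq:blow}, this shows that $(S_\lambda U^\varepsilon)(0,1)=c_0$ for some $\lambda=\lambda(\varepsilon)\leqslant C\varepsilon$. As $\varepsilon\to0$, the domains of these rescaled solutions exhaust the half-plane. The solutions lie between $U_0$ and $U_\infty$ and are locally uniformly Lipschitz, so a subsequence converges. The limit is the required $U$.
\end{proof}

For the rest of the paper, $U$ denotes this solution.

\section{Regularity}
\label{sec:reg}

The two types of singular orbit can be treated together, using \eqref{eq:M} for one and \eqref{eq:Mdual} for the other. Let $(X,r,V,p,q)$ stand for either $(F,\rho,U,2,3)$ or $(G,u,y,3,2)$. Put
\begin{gather*}
\Phi=V/r^{q+1},\qquad\psi=(p\Phi)^{1/p},\qquad\Lambda=(q+1)\Phi+r\Phi_r,\\
\Sigma=\Lambda^2+r^2\Phi_X^2/\psi^2,\qquad\hat W=(1-r^2\Sigma)^{1/2}.
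\end{gather*}
In the first case $\psi=1/\sigma$ and $\hat W=b/n$. In the second, $\psi=1/w$ and $\hat W=a/n$. In both cases $1/n=r\Lambda$, and the equation reads
\begin{equation}\label{eq:edge}
\frac1\psi\,\partial_X\Bigl(\frac{\Phi_X}{\psi\hat W}\Bigr)+\frac1r\,\partial_r\Bigl(\frac\Lambda{\hat W}\Bigr)=0.
\end{equation}

\begin{lemma}\label{lem:rem}
Suppose $\Phi$ solves \eqref{eq:edge} on $\{|X-X_0|<\delta,\ 0<r<\delta\}$, and that $\Phi$, $1/\Phi$, $1/\hat W$ and $r|\nabla\Phi|$ are bounded. Then $\Phi$ extends to $r=0$ as a smooth function of $(X,r^2)$. On smaller regions, its derivatives are bounded in terms of $\delta$ and the given bounds.
\end{lemma}

\begin{proof}
Interior estimates at scale $r$ give $r^k|\nabla^k\Phi|\leqslant C_k$ for all $k$. Regard $r$ as the radius in $\bR^{q+3}$, so that $\Lambda_r/r$ is the Laplacian $\Delta\Phi$ on that space. Then \eqref{eq:edge} becomes
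\begin{equation}\label{eq:high}
\frac1\psi\,\partial_X\Bigl(\frac{\Phi_X}\psi\Bigr)+\Delta\Phi=-\frac{r^2\Phi_X\Sigma_X/\psi^2+\Lambda(2\Sigma+r\Sigma_r)}{2\hat W^2},
\end{equation}
and the right-hand side is bounded. Since $r^{-2}$ is locally integrable, $\Phi$ is a bounded $W^{1,2}$ solution across $r=0$ of an equation of the form
\[
\partial_X(\psi^{-2}\Phi_X)+\Delta\Phi=O(1+|\nabla\Phi|^2).
\]
Such solutions are of class $C^{1,\gamma}$ for some $\gamma>0$ \cite{GG}. Interpolation now gives $r^2|\nabla^2\Phi|\leqslant Cr^{1/2}$, so the right-hand side of \eqref{eq:high} is H\"older continuous. By Schauder theory $\Phi$ is $C^{2,\gamma'}$. As $r^2$ and $r\partial_r$ are smooth on $\bR^{q+3}$, equation \eqref{eq:high} is a smooth quasi-linear equation, elliptic near $r=0$. Hence $\Phi$ is smooth, and being radial it is a smooth function of $(X,r^2)$. Each step comes with estimates.
\end{proof}

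\subsection{The negative axis}

By Lemma~\ref{lem:mono}, $U$ is regular for $F\leqslant0$, $y>0$.

\begin{proposition}\label{prop:axis}
Near each point $(F_0,0)$ with $F_0<0$, the function $\Phi=U/\rho^4$ extends to a smooth positive function of $(F,\rho^2)$. The same holds for $S_\lambda U$, with estimates that are uniform in $\lambda\leqslant1$.
\end{proposition}

\begin{proof}
From $U\geqslant U_0$ we have $\Phi\geqslant c$ near $(F_0,0)$. For an upper bound, choose $h$ as in Lemma~\ref{lem:super}, positive exactly on $(2F_0,F_0/2)$ and with slopes $\pm1$ outside this interval. Let $O=\{t>-\varepsilon^2,\ 0<y<1\}$, which lies in $F<0$ for small $\varepsilon$. Where $t=-\varepsilon^2$ we have $V^{h,\varepsilon}\geqslant y\geqslant U$. On $y=1$ we have $U\leqslant U(0,1)<1$, whilst $V^{h,\varepsilon}\to1$ as $\varepsilon\to0$. So Lemma~\ref{lem:max}(iv) gives $U\leqslant V^{h,\varepsilon}$ on $O$ for some small $\varepsilon$. Thus $6\varepsilon hu^3\leqslant9y^2$, and $\Phi\leqslant C$ near $(F_0,0)$. Since $U_0\leqslant S_\lambda U\leqslant U$, both bounds also hold for the rescaled solutions. The rest of the argument uses only these bounds and \eqref{eq:mono}.

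Next we bound $W$ from below. Near a point $(F_*,y_*)$ with $\rho_*$ small, put
\[
F=F_*+\rho_*^2\tilde F,\qquad y=y_*+\rho_*^4\tilde y,\qquad u=\rho_*^2\tilde u.
\]
On a disc in $(\tilde F,\tilde y)$ of any fixed radius we have $\rho/\rho_*\to1$ smoothly as $\rho_*\to0$, and $c\leqslant\tilde u\leqslant C$ with constants independent of the radius. Up to a constant factor, the metrics \eqref{eq:lor} converge to $\tilde u(-d\tilde u^2+d\tilde F^2+\tilde u^{-2}d\tilde y^2)$. For a small fixed $\delta$, Theorem~\ref{thm:B}(ii) applies with $\tau=\tilde u-\delta(\tilde F^2+\tilde y^2)$. It gives $W\geqslant c$ at $(F_*,y_*)$.

Finally, suppose $\rho|\nabla\Phi|$ is unbounded, where the gradient is taken in $(F,\rho)$. The usual point selection argument gives points $x_k$ with $N_k=|\nabla\Phi(x_k)|$ and $\rho(x_k)N_k/k\to\infty$, such that $|\nabla\Phi|\leqslant2N_k$ on the disc of radius $k/N_k$ about $x_k$. Dilate these discs by $N_k$. As $W\geqslant c$, a subsequence converges smoothly to a bounded function $\Phi_\infty$ on the plane, with unit gradient at the origin. Inequality \eqref{eq:mono} gives $|F|U_F\leqslant2yU_y$, so $|\Phi_F|\leqslant C(1+\rho|\Phi_\rho|)$. Hence $\Phi_\infty$ depends only on the second variable. The limit of \eqref{eq:edge} says that $\Phi_\infty'(1-\kappa\Phi_\infty'^2)^{-1/2}$ is constant, for some $\kappa\geqslant0$. So $\Phi_\infty$ is affine, bounded and non-constant, which is absurd. We may therefore apply Lemma~\ref{lem:rem}.
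\end{proof}

\subsection{The interior}

\begin{proposition}\label{prop:int}
The solution $U$ is regular, with $a>0$, on the whole of $\{y>0\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mono}, it is enough to show that the graph contains no curved generator. Suppose it contains the one with parameter $D_0$. On this generator, for $y\geqslant1$, we have $F\leqslant\frac12D_0\log y+C$ and $y\leqslant U\leqslant Cy$. By monotonicity, $U\leqslant Cy$ to the left of it as well.

Given $F<0$ and $y\geqslant1$, follow the curve $s\mapsto(F+D_0s,\,e^sy)$. It meets the projection of the generator at a time $s\leqslant C(1+|F|+\log y)$. Up to that time, \eqref{eq:causal} shows that the derivative of $U-y$ along the curve is at most $C$. Hence
\begin{equation}\label{eq:horo}
y-U(F,y)\leqslant C(1+|F|+\log y)\qquad\text{for }F<0,\ y\geqslant1.
\end{equation}

On the other hand, in $F<0$ equation \eqref{eq:M} gives
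\begin{equation}\label{eq:transport}
\partial_y\Bigl(\frac1K\Bigr)+\partial_F\Bigl(\frac au\cdot\frac1K\Bigr)=-\frac{au_F}{u^2K}\leqslant0.
\end{equation}
We think of $1/K$ as a density that moves with velocity $a/u$. By \eqref{eq:mono} and $n\geqslant1$,
\[
0\leqslant\frac au\leqslant\frac{y-U}{U|F|}.
\]
Let $L$ be large, and consider $-3L\leqslant F\leqslant-L$ and $0<y\leqslant L^4$. By \eqref{eq:horo} there is a constant $C_1$, independent of $L$, such that the velocity is at most $C/y$ for $y\geqslant C_1L$. For $y\leqslant C_1L$ we use $U\geqslant U_0\geqslant cy^{4/3}L^{-2/3}$ to bound it by $C(yL)^{-1/3}$. The integral of these bounds over $0<y\leqslant L^4$ is $O(L^{1/3})$. So a curve that starts at $(-3L,0)$ and moves to the right at these speeds remains in $F\leqslant-2L$. Integrating \eqref{eq:transport} between this curve and $F=-L$, we obtain
\[
\int_{-2L}^{-L}\frac{dF}{K(F,y)}\leqslant\int_{-3L}^{-L}\frac{dF}{K(F,0)}\leqslant CL\qquad\text{for }y\leqslant L^4.
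\]
Here we have used that $1/K(F,0)=4\Phi(F,0)$ is non-decreasing in $F$.

Thus, for each $y\in[1,L^4]$, we have $b\geqslant c/\rho$ on at least half of $[-2L,-L]$. At such points $\partial_y(y-U)=1-1/n\geqslant c\rho^{-2}$, and elsewhere this derivative is non-negative. So the mean of $y-U$ over $[-2L,-L]\times\{L^4\}$ is at least $cL^{4/3}$. For large $L$ this contradicts \eqref{eq:horo}.
\end{proof}

It follows that $G$ is defined on the whole of $\{y>0\}$, and that the map $(\sigma,w)$ is injective there. Its image contains the sector $\{z<\frac32\}$, that is $\{U>y\}$. On this sector $(G,u)$ is injective too, since $G$ increases with $y$ along each level set of $u$.

The convergence \eqref{eq:blow} is now smooth on compact subsets of $\{y>0\}$. Indeed, write $U_0=\frac12u_0^2$. Near any point $x_0$, one may apply Theorem~\ref{thm:B}(ii) with $\tau=u-u_0+\delta(\delta^2-|x-x_0|^2)$, where $x=(F,y)$ and $\delta$ is small.

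\subsection{The dual axis}

We now study the region where $z$ is small. The only information used is \eqref{eq:pinch} and \eqref{eq:nbound}, so all constants are unchanged by rescaling.

\begin{proposition}\label{prop:cusp}
There is a $z_0>0$ with the following property. Let $x$ be a point with $z(x)\leqslant z_0$, and rescale so that $w(x)=1$. Then the image of the sector under $(G,u)$ contains the set $\{|G-G(x)|\leqslant2z_0,\ 0<u\leqslant2z_0\}$. On this set $\frac12\leqslant w\leqslant2$, and $\Phi=y/u^3$ extends to $u=0$ as a smooth function of $(G,u^2)$, with uniform estimates.
\end{proposition}

\begin{proof}
Put $s_1=1/zn$ and $s_2=b/zn$. By \eqref{eq:nbound}, these are bounded for small $z$. From \eqref{eq:dG} and \eqref{eq:dF} we have
\begin{gather}
d\log w=\frac1u\Bigl((1-s_1)\,du-\frac{s_2}w\,dG\Bigr),\label{eq:logw}\\
\hat W\,dF=du-z^2s_1\Bigl(s_1\,du+\frac{s_2}w\,dG\Bigr),\qquad\hat W^2=1-z^2(s_1^2+s_2^2).\label{eq:dFdual}
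\end{gather}
Consider a point with $w=1$ and $u=z=\epsilon$ small. By \eqref{eq:logw}, paths in the $(G,u)$-plane that start at this point and have length at most $c\epsilon$ lift to a compact subset of the sector, on which $w$ is close to $1$. So $\Phi$ is defined on a disc of radius $c\epsilon$, with $\epsilon|\nabla\Phi|\leqslant C$. Interior estimates for \eqref{eq:edge} bound $\epsilon^k|\nabla^k\Phi|$ on a smaller disc.

Now let
\[
J=u-F-\tfrac16\sigma^3=u\,(1-f-\tfrac16z^2).
\]
On this disc $|J|\leqslant C\epsilon^5$ by \eqref{eq:pinch}, and $|\nabla^2J|\leqslant C\epsilon$ by \eqref{eq:dFdual} and the estimates for $\Phi$. Interpolating, we get $|\nabla J|\leqslant C\epsilon^3$ at the centre. However, \eqref{eq:logw} and \eqref{eq:dFdual} give
\[
dJ=z^2\Bigl(\tfrac12\bigl((s_1-1)^2-s_2^2\bigr)\,du+(s_1-1)s_2\,\frac{dG}w\Bigr)+O(z^4).
\]
The main term has length $\frac12z^2((s_1-1)^2+s_2^2)$ at the centre. Hence
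\[
(s_1-1)^2+s_2^2\leqslant Cz,
\]
and by rescaling this holds at all points where $z$ is small.

Returning to \eqref{eq:logw}, we see that $|\nabla\log w|\leqslant Cu^{-1/2}$ as long as $\frac12\leqslant w\leqslant2$. Any point of $\{|G-G(x)|\leqslant3z_0,\ 0<u\leqslant3z_0\}$ can be reached from $x$ by moving up to $u=3z_0$, then horizontally, and then down. Along such a path $\log w$ changes by at most $Cz_0^{1/2}$. So for small $z_0$ these paths lift to the sector, with $\frac12\leqslant w\leqslant2$. Lemma~\ref{lem:rem} completes the proof.
\end{proof}

\section{The metric on $\bR^7$}
\label{sec:metric}

Propositions~\ref{prop:G2} and~\ref{prop:int} give a torsion-free $G_2$-structure $\phi$ on $\{y>0\}\times\cO$. We now complete this manifold.

\subsection{Singular orbits}

Near the negative $F$-axis, we use $(F,\;\xi,\;\rho\gamma\tilde\gamma^{-1})\in\bR\times S^2\times\bR^4$ as a chart. This adds an orbit $S^2$ for each $F<0$. On $\{z<z_0\}$, we use $(G,\;u\xi,\;\gamma\tilde\gamma^{-1})\in\bR\times\bR^3\times S^3$. By Proposition~\ref{prop:cusp}, this adds an orbit $S^3$ for each $G$ in the open interval $G(\{z<z_0\})$. Call the resulting manifold $M^\circ$. The functions $\sigma$ and $w$ extend continuously to $M^\circ$. The first family of orbits has $w=0<\sigma$ and the second has $\sigma=0<w$.

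\begin{proposition}\label{prop:smooth}
The form $\phi$ extends to a smooth torsion-free $G_2$-structure on $M^\circ$.
\end{proposition}

\begin{proof}
Consider the first chart. We have $u=\rho^2\psi$ and $\mu=(dF-u_F\,du)/W$. By Proposition~\ref{prop:axis}, $\mu-dF$ is $\rho^2$ times a smooth one-form in $(F,\rho^2)$. Also
\[
\phi=d\bigl(u\,\omega_1+(\mu-dF)\wedge\eta\bigr)+2\,dF\wedge\tilde e_{12}.
\]
The forms $\rho^2\theta_i$ are smooth on $\bR^4$, and $\tilde e_1,\tilde e_2$ are pulled back from $S^2$. Since
\[
\omega_1=(e_2-\tilde e_2)\wedge\tilde e_1-(e_1-\tilde e_1)\wedge\tilde e_2-2\tilde e_{12},
\]
both $\rho^2\eta$ and $\rho^2\omega_1$ are smooth. Hence so is $\phi$.

In the second chart, write
\[
\beta=u(\omega_0+\omega_1)+\mu\wedge\eta+(F-u)\,\omega_0.
\]
By \eqref{eq:theta}, the forms $u(\omega_0+\omega_1)$ and $u\eta$ are smooth. So is $u^3\omega_0$, since $\tilde e_{12}$ and $e_{12}$ are the area forms of the unit vectors $\xi$ and $\Ad_{\gamma\tilde\gamma^{-1}}\xi$. From \eqref{eq:stars},
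\[
\mu=\frac u{\hat W}\Bigl(\frac{\Phi_G}\psi\,u\,du-\psi\Lambda\,dG\Bigr),
\]
so $\mu\wedge\eta$ is smooth. By \eqref{eq:dFdual}, $\partial_u(F-u)$ is $u^2$ times a smooth function of $(G,u^2)$. Also $F-u\to0$ as $u\to0$, by \eqref{eq:pinch}. Thus $F-u$ is $u^3$ times such a function, and $\beta$ is smooth.

In the notation of section~\ref{sec:reg}, the volume form of $\phi$ is
\[
\pm\tfrac12\Lambda^2\hat W^{-1}\,r^q\,dr\wedge dX\wedge\eta\wedge\omega_1^2
\]
in both charts. As $r$ is the radius in $\bR^{q+1}$ and $\Lambda>0$ at $r=0$, this does not degenerate on the added orbits. So the limiting three-form is a $G_2$-structure, and it is torsion-free by continuity.
\end{proof}

\subsection{The fixed point}

Via \eqref{eq:polar}, the functions $(\sigma,w)$ define an equivariant map $\Xi\colon M^\circ\to\bR^7\setminus\{0\}$. It is injective on the union of the principal orbits. It is also smooth, since $(\sigma,w)=(1/\psi,\rho\psi)$ in the first chart and $(\sigma,w)=(u\psi^2,1/\psi)$ in the second.

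As $\lambda\to0$, the solutions $S_\lambda U$ converge smoothly to $U_0$ in the interior. We normalise the corresponding functions $G$ at an interior point, so that they converge too. The uniform estimates of Propositions~\ref{prop:axis} and~\ref{prop:cusp} then give smooth convergence in the two charts. Together with Example~\ref{ex:flat}, this shows that $\Xi$ identifies $\{\sigma+w<\epsilon\}\subset M^\circ$, for some $\epsilon>0$, with a punctured neighbourhood of $0\in\bR^7$. It also shows that in these coordinates the rescalings of $g$ about $0$ converge smoothly to a flat metric on each annulus.

\begin{proposition}\label{prop:origin}
Adding the point $0$ to $M^\circ$ gives a smooth torsion-free $G_2$-manifold $M$, and $M$ is diffeomorphic to $\bR^7$.
\end{proposition}

\begin{proof}
Let $r$ now be the distance from $0$ in the flat metric. The convergence just described gives $|\Rm|=o(r^{-2})$, and
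\[
\Delta_gr^{-k}=(k(k-5)+o(1))\,r^{-k-2}.
\]
Since $g$ is Ricci-flat, $\Delta_g|\Rm|\geqslant-C|\Rm|^2$. Near $0$, the functions $r^{-1}$ and $r^{-3}$ are positive supersolutions of $\Delta_g+C|\Rm|$. The maximum principle gives $|\Rm|\leqslant C'r^{-1}+\delta r^{-3}$ for every $\delta>0$, with $C'$ independent of $\delta$. Hence $|\Rm|^{7/2}$ is integrable near $0$.

By Bando, Kasue \& Nakajima \cite[Theorem 5.1]{BKN}, an Einstein metric with a point singularity and connected punctured neighbourhoods extends as a smooth orbifold metric, provided that its curvature is in $L^{\dim/2}$, it satisfies the Sobolev inequality, and balls about the point have at most Euclidean volume growth. The last two conditions hold because $g$ is uniformly equivalent to the flat metric. The orbifold group is trivial, since a punctured ball is simply-connected. So $M$ is a smooth Riemannian manifold. The parallel form $\phi$ and the isometric action of $\SO(4)$ extend over $0$, and the isotropy representation is $\bR^3\oplus\bR^4$.

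The orbit space of $M$ is a surface with interior $\{y>0\}$. Its boundary is a single line, made up of the two intervals of singular orbits joined at $0$. Such a surface is a closed half-plane, so there is a homeomorphism to the quadrant $\{\sigma,w\geqslant0\}$ that matches the orbit types. Both $M$ and $\bR^7$ are obtained from the product of this quadrant with $\cO$ by the same identifications, and so they are homeomorphic. By Stallings \cite{Stallings}, a smooth manifold homeomorphic to $\bR^7$ is diffeomorphic to it.
\end{proof}

\subsection{Completeness and holonomy}

\begin{proposition}\label{prop:complete}
The metric $g$ on $M$ is complete.
\end{proposition}

\begin{proof}
Put $N=u+|F|$. By \eqref{eq:pinch} we have $N\geqslant u-F\geqslant\frac16\sigma^3$. By \eqref{eq:grad} and \eqref{eq:nbound},
\[
|dN|\leqslant2\rho n\leqslant C(\sigma^2+w^2).
\]
On $\{z\leqslant z_0\}$ we have $|dw|\leqslant C$. Indeed, this statement is scale-invariant. At a point with $w=1$, both $|du|$ and $|dG|$ are bounded, and so are the derivatives of $w(G,u)$, by Proposition~\ref{prop:cusp}.

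Choose $C_2$ so large that $w\geqslant C_2N^{1/3}$ implies $z\leqslant z_0$, and set
\[
\ell=\max(w,\,C_2N^{1/3}).
\]
Where the first entry is the larger, $|d\ell|=|dw|$ is bounded. Where the second is the larger, $\sigma^2+w^2\leqslant CN^{2/3}$, and again $|d\ell|$ is bounded. So $\ell$ is Lipschitz, and it remains to show that it is proper.

Take a sequence of principal orbits on which $\ell$ is bounded. Then $F$, $u$, $\sigma$, $w$ and $y$ are bounded, and we may assume that they converge. If the limit of $y$ is positive, the orbits converge in $M^\circ$. If $y\to0$ and the limit of $F$ is negative, they converge in the first chart. Otherwise $u-F\to0$, and so $\sigma\to0$. If also $w\to0$, the orbits converge to the fixed point. In the remaining case $z\to0$ and $w$ has a positive limit. Then Proposition~\ref{prop:cusp} shows that the orbits eventually lie in a compact subset of the second chart. As the principal orbits are dense, $\ell$ is proper.
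\end{proof}

\begin{proposition}\label{prop:hol}
The holonomy group of $g$ is $G_2$.
\end{proposition}

\begin{proof}
Suppose not. Then the parallel vector fields form a non-zero $\SO(4)$-submodule of $T_0M=\bR^3\oplus\bR^4$, which is closed under the cross product defined by $\phi$. Any such submodule contains $\bR^3$. So $M$ splits isometrically as the product of $\bR^3$ and a Ricci-flat four-manifold. The second factor is rotationally symmetric about $0$, hence conformally flat, and therefore flat.

Thus $M$ is flat $\bR^7$. Its dilations about $0$ commute with $\SO(4)$ and rescale $\phi$ and $*\phi$. They therefore rescale the multi-moment maps of Remark~\ref{rem:mm}, normalised to vanish at $0$, so that $u$, $\rho$ and $G$ have degrees $3$, $2$ and $4$. By \eqref{eq:dG} and \eqref{eq:dF}, the function $G(U,y)$ determines $n$, $K$, $D$ and $dF$. Hence $F$, which also vanishes at $0$, has degree $3$. This means that $U$ is homogeneous. Then \eqref{eq:blow} gives $U=U_0$, contradicting Theorem~\ref{thm:ex}.
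\end{proof}

Propositions~\ref{prop:origin}, \ref{prop:complete} and~\ref{prop:hol} together give our main result.

\begin{theorem}\label{thm:main}
There is a complete Riemannian metric on $\bR^7$ whose holonomy group is equal to $G_2$. The metric and its parallel three-form are preserved by an action of $\SO(4)$ that has cohomogeneity two and a single fixed point. \qed
\end{theorem}

\begin{remark}
We have not determined the geometry of this metric at infinity. As $\lambda\to\infty$, the solutions $S_\lambda U$ increase to a homogeneous weak solution other than $U_0$, so by Proposition~\ref{prop:hom} the limit contains the vertical generator over $F=0$. This suggests that the tangent cone at infinity is the product of $\bR$ with the conifold. The metric would then interpolate, along the $\bR$-factor, between the smoothing of the conifold and its small resolution. We do not prove this description, nor do we address uniqueness.
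\end{remark}

\end{document}
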